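\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\step}[2]{\par\medskip\noindent{\bf #1.} #2\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

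\title[Uniformization under non-negative holomorphic sectional curvature]{Uniformization of K\"ahler manifolds with non-negative holomorphic sectional curvature and large volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete K\"ahler manifold with non-negative holomorphic sectional curvature is biholomorphic to $\C^n$ if its asymptotic volume ratio is at least $8/9$. The same is true if, in one large degree, it carries at least $8/9$ of the Euclidean number of holomorphic functions with polynomial growth. No other assumption on curvature or topology is made. Some constant is necessary: a blow-up of $\C^n$ has volume ratio $1/4$, and gives a negative answer to a question of Chu-Deng-Hao-Li.
\end{abstract}

\maketitle

\section{Introduction}

A complete non-compact Riemann surface of positive curvature is conformal to the plane. Much of the function theory on non-compact K\"ahler manifolds grew out of the attempt to extend this fact to higher dimensions.

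\begin{conjecture}[Yau's Uniformization Conjecture]
A complete non-compact $n$-dimensional K\"ahler manifold with positive holomorphic bisectional curvature is biholomorphic to $\C^n$.
\end{conjecture}

After the work of Mok-Siu-Yau \cite{MSY81}, Chau-Tam \cite{CT06} and many others, Liu \cite{Liu19} and Lee-Tam \cite{LT20} showed that non-negative bisectional curvature and maximal volume growth force the manifold to be $\C^n$. Datar-Pingali-Seshadri \cite{DPS26} treated surfaces of positive sectional curvature, and a proof of the full conjecture has been announced in \cite{OAI26}. For non-negative Ricci curvature, Liu-Sz\'ekelyhidi \cite{LS22} obtained $\C^n$ when the asymptotic volume ratio is at least $1-\ve(n)$.

Each of these results has a lower bound on the Ricci curvature at its disposal. This paper concerns the other classical weakening of bisectional curvature.

\begin{definition}
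A K\"ahler manifold has non-negative holomorphic sectional curvature if $R(v,\ov v,v,\ov v)\geq0$ for every $(1,0)$-vector $v$.
\end{definition}

This condition does not control the sign of the Ricci curvature \cite{Hitchin75}. It is nevertheless the natural condition for function theory, since Liu \cite{Liu16a} proved that it is equivalent to the three circle theorem. Fix $p_0\in M$. For real $d\geq 0$, let $\O_d(M)$ be the space of holomorphic functions $f$ with $|f|\leq C(1+r_{p_0})^d$, where $r_{p_0}$ is the distance from $p_0$. The following estimate was first proved for bisectional curvature by Ni \cite{Ni04} and Chen-Fu-Yin-Zhu \cite{CFYZ06}.

\begin{theorem}[Liu \cite{Liu16a}]
Let $(M,\omega)$ be a complete $n$-dimensional K\"ahler manifold with non-negative holomorphic sectional curvature. Then $\dim\O_d(M)\leq\dim\O_d(\C^n)$ for each integer $d\geq1$, with equality only for flat $\C^n$.
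\end{theorem}

Apart from this rigid case, we know of no theorem that identifies the complex structure of a non-compact $M$ of dimension $n\geq2$ from this curvature condition and a growth condition. We prove such theorems here.

\subsection{Volume rigidity}

Our main result is the following. Its constant does not depend on the dimension.

\begin{theorem}[Volume Rigidity]\label{volume thm}
Let $(M,\omega)$ be a complete $n$-dimensional K\"ahler manifold with non-negative holomorphic sectional curvature. Suppose that
\begin{equation}\tag{V}\label{V}
\limsup_{R\to\infty}\frac{\vol(B_R(p_0))}{\vol(B_R\subset\C^n)}\geq\frac89 .
\end{equation}
Then there is a biholomorphism $(f_1,\ldots,f_n):M\to\C^n$ with all $f_i\in\O_d(M)$ for some $d<3/2$. Moreover, the ring of holomorphic functions with polynomial growth is $\C[f_1,\ldots,f_n]$.
\end{theorem}

We do not assume that $M$ is Stein or simply-connected, or that it has any non-constant holomorphic function. For non-negative bisectional curvature, the finite generation of this ring was conjectured by Yau and proved by Liu \cite{Liu16b}.

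\subsection{Dimension rigidity}

Chu-Deng-Hao-Li \cite{CDHL25} proved that a complete K\"ahler manifold with non-negative bisectional curvature is biholomorphic to $\C^n$ as soon as
\begin{equation}\label{N3}
\dim\O_d(M)\geq\binom{n-1+d}{d}+1
\end{equation}
for one integer $d\geq1$. They asked whether non-negative holomorphic sectional curvature suffices \cite[Question 6.3]{CDHL25}. It does not.

\begin{proposition}\label{example prop}
For $n\geq2$, the blow-up of $\C^n$ along a linear subspace of codimension two has a complete K\"ahler metric with non-negative holomorphic sectional curvature, asymptotic volume ratio $1/4$, and
\[
\dim\O_d\geq\big(\tfrac14-o(1)\big)\dim\O_d(\C^n)\quad\text{as $d\to\infty$}.
\]
In particular, \eqref{N3} holds for all large $d$.
\end{proposition}

Thus any sufficient lower bound for $\dim\O_d(M)$ must have order $d^n$. We show that a bound of this order is enough.

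\begin{theorem}[Dimension Rigidity]\label{dimension thm}
There is $d_0(n)$ with the following property. Let $(M,\omega)$ be a complete $n$-dimensional K\"ahler manifold with non-negative holomorphic sectional curvature. If
\begin{equation}\tag{D}\label{D}
\dim\O_d(M)\geq\tfrac89\dim\O_d(\C^n)\quad\text{for one integer $d\geq d_0(n)$},
\end{equation}
then the conclusions of Theorem \ref{volume thm} hold.
\end{theorem}

There is also a criterion in low degree, whose proof is elementary.

\begin{theorem}\label{low degree thm}
Let $(M,\omega)$ be a complete $n$-dimensional K\"ahler manifold with non-negative holomorphic sectional curvature. If $\dim\O_d(M)\geq n+1$ for some real $d<3/2$, then the conclusions of Theorem \ref{volume thm} hold.
\end{theorem}

\begin{remark}
We have not found the optimal constant in \eqref{V} or \eqref{D}. By Proposition \ref{example prop}, it lies between $1/4$ and $8/9$.
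\end{remark}

Let us outline the proof. Without a Ricci bound, neither the Cheeger-Colding theory nor the usual $L^2$-construction of holomorphic functions is available. We first concentrate the volume of large balls by the complex Monge-Amp\`ere equation, and obtain plurisubharmonic weights of logarithmic growth. With these weights we construct holomorphic $n$-forms, for which the $L^2$-estimate has no curvature term. The constant $8/9$ makes the forms grow so slowly that a Wronskian argument trivializes the canonical bundle. Quotients of forms are then holomorphic functions. A Koebe-type theorem and a continuity argument in the scale show that they are global coordinates.

Several ingredients adapt known ideas. Concentration of mass is due to Demailly \cite{Demailly93}, and our envelopes are of the Hele-Shaw type studied by Ross-Witt Nystr\"om \cite{RWN15}. Proposition \ref{Remez} follows the doubling index method of Logunov-Malinnikova \cite{LM18}. Sobolev inequalities were derived from auxiliary Monge-Amp\`ere equations by Guo-Phong-Song-Sturm \cite{GPSS23}. The use of initial monomials comes from Okounkov bodies \cite{LM09}, and the continuity argument is modelled on Anderson \cite{Anderson90}. For holomorphic sectional curvature on closed manifolds, sharp volume bounds were proved by Datar-Seshadri \cite{DS26} and, for balls, by Ge-Zhang \cite{GZ26}.

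\medskip

Section \ref{prelim} fixes notation and states the results we quote. Section \ref{psh section} constructs the weights and proves a mean value inequality. Section \ref{Koebe section} contains the Koebe-type theorem and Theorem \ref{low degree thm}. The forms are constructed in Section \ref{forms section}, and Theorems \ref{volume thm} and \ref{dimension thm} are proved in Section \ref{proof section}. The example is computed in Section \ref{examples}, and Section \ref{questions} lists open questions.

\section{Preliminaries}\label{prelim}

Until the end of Section \ref{proof section}, $(M,\omega)$ is a complete connected $n$-dimensional K\"ahler manifold with non-negative holomorphic sectional curvature.

\subsection{Definitions}

We put $dd^c=\frac{\sqrt{-1}}{2}\partial\dbar$, so that $\omega_{\C^n}=dd^c|z|^2$. We write $|E|=\int_E\omega^n$; a Euclidean ball of radius $R$ then has measure $\pi^nR^{2n}$. Functions on $M$ are integrated against $\omega^n$, and $\fint$ denotes the average. The distance from $x$ is $r_x$. Positive constants $c,C$ depend only on $n$ unless stated otherwise. We abbreviate plurisubharmonic to psh, and exclude the constant $-\infty$. For an upper semicontinuous function $\vp$, set
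\[
m_\vp(x,\rho)=\max_{\ov B_\rho(x)}\vp .
\]

\begin{definition}[Lelong Class]
$\L$ is the set of psh functions $\psi$ on $M$ such that $\psi-\log(1+r_{p_0}^2)$ is bounded above.
\end{definition}

\begin{definition}[Chart]
Let $A\geq4$ and $T\geq5$. An $(A,T)$-chart at $(y,\rho)$ is a biholomorphism $z$ from a neighborhood of $y$ onto $\{|z|<T\}\subset\C^n$ such that
\[
z(y)=0,\qquad \ov B_\rho(y)\subset\{|z|\leq1\},\qquad r_y\leq A\rho(1+|z|).
\]
\end{definition}

Rescaled normal coordinates give such charts for all small $\rho$, locally uniformly in $y$.

For a closed positive $(1,1)$-current $\Gamma$, let $\theta(\Gamma)$ be its absolutely continuous part, and let $\theta_\psi=\theta(dd^c\psi)$. Products and inequalities of such forms are understood pointwise almost everywhere.

\subsection{Previous results}

We use the Bedford-Taylor calculus \cite{BT82} freely.

\begin{lemma}\label{ac lemma}
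\begin{enumerate}
\item[(i)] If $\Gamma$ has locally bounded potentials and $\Gamma^n\geq f\omega^n$, then $\theta(\Gamma)^n\geq f\omega^n$.
\item[(ii)] If $\Gamma_j\to\Gamma$ weakly, $\theta(\Gamma_j)^n\geq f_j\omega^n$, and $0\leq f_j\to f$ a.e., then $\theta(\Gamma)^n\geq f\omega^n$.
\item[(iii)] If $\psi$ is psh, $a>0$ and $\tilde\psi=\log(e^\psi+a)$, then $\theta_{\tilde\psi}\geq\frac{e^\psi}{e^\psi+a}\theta_\psi$. Moreover $\theta_{\tilde\psi}^j\wedge\beta^{n-j}\leq(dd^c\tilde\psi)^j\wedge\beta^{n-j}$ for every K\"ahler form $\beta$.
\item[(iv)] If $U$ is psh on $\C^n$ and $U-\log(1+|z|^2)$ is bounded above, then $\int\theta_U^n\leq\pi^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In coordinates, $\det\theta(\Gamma)\geq g$ holds a.e.\ exactly when $\mathrm{tr}(H\Gamma)\geq ng^{1/n}$ as measures for every constant positive Hermitian matrix $H$ with $\det H=1$. So (i) follows from the main theorem of \cite{GLZ19}, and (ii) from Fatou's lemma. Statements (iii) and (iv) are standard for smooth functions, and extend by mollification and Fatou's lemma.
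\end{proof}

\begin{theorem}[Demailly {\cite[Th\'eor\`eme 5.1]{Demailly82}}]\label{L2}
Let $\Phi$ be a locally bounded psh function on a complete K\"ahler manifold, and let $\alpha$ be a smooth $\dbar$-closed $(n,1)$-form with compact support. Then $\alpha=\dbar v$ with
\[
\int|v|^2e^{-\Phi}\leq C\int|\alpha|^2_{\theta_\Phi}e^{-\Phi},
\]
provided the right side is finite. There the $(0,1)$-part of $\alpha$ is measured with $\theta_\Phi$.
\end{theorem}

On $\CP^n$ we use the Fubini-Study measure and homogeneous coordinates $x=(x_0,\ldots,x_n)$ with $|x|=1$. Put $z_i=x_i/x_0$, so that $|x_0|^{-2}=1+|z|^2$.

\begin{theorem}[Darvas-Xia {\cite[Theorem 1.4]{DX22}}]\label{DX}
Let $U$ be a locally bounded psh function on $\C^n$ such that $u=U-\log(1+|z|^2)$ is bounded above. Let $W_m$ be the space of homogeneous polynomials $P(x)$ of degree $m$ with $\int_{\CP^n}|P|^2e^{-mu}<\infty$. Then
\[
\lim_{m\to\infty}n!\,m^{-n}\dim W_m\geq\pi^{-n}\int_{\C^n}(dd^cU)^n .
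\]
\end{theorem}

\begin{theorem}[Demailly-Koll\'ar {\cite[Theorem 0.2]{DK01}}]\label{DK}
Let psh functions $\psi_j$ converge to $\psi$ in $L^1$ near a compact set $K$. If $e^{-q\psi}$ is integrable near $K$ for some $q>1$, then $e^{-\psi_j}$ is integrable near $K$ for large $j$.
\end{theorem}

\begin{theorem}[Gr\"unbaum's Inequality, see {\cite[Lemma 5.12]{LV07}}]\label{Grunbaum}
A log-concave probability density on $\R^N$ gives mass at least $1/e$ to every closed half-space that contains its barycenter.
\end{theorem}

\subsection{Three circle theorem}

The case $a=0$ of the next lemma is Liu's theorem \cite{Liu16a}, and we follow his proof.

\begin{lemma}\label{three circle}
Let $a\geq0$ and let $\vp$ be $a\omega$-psh on $B_R(x)$. Then $m_\vp(x,\rho)+a\rho^2$ is a convex function of $\log\rho$ for $\rho<R$.
\end{lemma}

\begin{proof}
Otherwise, for some $\ve>0$, a function $g(\rho)=b_0+b_1\log\rho-(a+\ve)\rho^2$ touches $m_\vp(x,\cdot)$ locally from above at some $\rho_0$. Since $m_\vp$ is non-decreasing and $g$ is strictly concave in $\log\rho$, we have $g'(\rho_0)>0$. Hence the maximum over $\ov B_{\rho_0}(x)$ is attained at a point $y$ with $r_x(y)=\rho_0$.

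Let $\gamma$ be a unit speed minimal geodesic from $x$ to $y$, and $e=\gamma'(\rho_0)$. For small $\delta>0$, the function $\tilde r=\delta+r_{\gamma(\delta)}$ is smooth near $y$, and $g(\tilde r)$ touches $\vp$ from above at $y$. We have $\nabla^2\tilde r(e,e)=0$. The second variation along a linear multiple of $J\gamma'$ gives $\nabla^2\tilde r(Je,Je)\leq(\rho_0-\delta)^{-1}$. Thus
\[
dd^cg(\tilde r)(e,Je)\leq\frac14\Big(g''(\rho_0)+\frac{g'(\rho_0)}{\rho_0-\delta}\Big)=-a-\ve+O(\delta),
\]
which contradicts $a\omega+dd^c\vp\geq0$ for small $\delta$.
\end{proof}

We record some consequences. If $g$ is holomorphic on $B_R(x)$ and $g(x)=0$, then $m_{|g|}(x,\rho)/\rho$ is non-decreasing. If $0\neq g\in\O_d(M)$, then $m_{|g|}(x,\rho)/\rho^d$ is non-increasing, so $g$ vanishes to order at most $d$. For $\psi\in\L$ and $s\leq s'$,
\begin{equation}\label{slope}
m_\psi(x,s')-m_\psi(x,s)\leq2\log(s'/s).
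\end{equation}
If $\vp\leq0$ is $\omega$-psh on $M$ and $m_\vp(x,R)=0$, then $m_\vp(x,\rho)+\rho^2$ equals $\rho^2$ for $\rho\geq R$. So for $s\leq s'$,
\begin{equation}\label{slope omega}
m_\vp(x,s')-m_\vp(x,s)\leq2R^2\log(s'/s).
\end{equation}

\subsection{Two elementary lemmas}

\begin{lemma}\label{picking}
Let $\sigma:M\to[0,\infty]$, $\sigma(x_0)<\infty$ and $\Lambda>0$. Suppose $\sigma$ has a positive lower bound on $\ov B_{2\Lambda\sigma(x_0)}(x_0)$. Then this ball contains a point $x$ such that $\sigma(x)\leq\sigma(x_0)$ and $\sigma\geq\sigma(x)/2$ on $B_{\Lambda\sigma(x)}(x)$.
\end{lemma}

\begin{proof}
Start at $x_0$. Whenever the condition fails, move to a point that violates it. The total displacement is at most $2\Lambda\sigma(x_0)$, so the process stops.
\end{proof}

\begin{lemma}\label{lattice}
If $S\subset\{\alpha\in\mathbb{N}^n:|\alpha|\leq m\}$, then $\vol(\conv S)\geq\#S-Cm^{n-1}$.
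\end{lemma}

\begin{proof}
The unit cubes centered on $S$ lie in the $\sqrt n$-neighborhood of $\conv S$. Apply Steiner's formula and the monotonicity of mixed volumes.
\end{proof}

\section{Plurisubharmonic functions and mean value inequality}\label{psh section}

\subsection{Envelopes and volume doubling}

In the next two lemmas, $\eta\geq\omega$ is a K\"ahler form on $M$, $\eta_\vp=\eta+dd^c\vp$, and balls are concentric $\omega$-balls.

\begin{lemma}\label{mass}
Let $\vp$ be $\eta$-psh.
\begin{enumerate}
\item[(i)] If $-t\leq\vp\leq0$ on $B_{\rho+\delta}$, then for $0\leq i\leq n$,
\[
\int_{B_\rho}\eta^i\wedge\eta_\vp^{n-i}\leq C(1+t\delta^{-2})^n\int_{B_{\rho+\delta}}\eta^n .
\]
\item[(ii)] If $-t\leq\vp\leq0$ on $M$ and $\mu=\int_{\{\vp<0\}}\eta_\vp^n<\infty$, then for each integer $N\geq1$,
\[
\frac1t\int_{B_\rho}|\vp|\,\eta^n\leq C\mu+\frac{C^N}{N!}\int_{B_{\rho+(N+1)\sqrt t}}\eta^n .
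\]
\item[(iii)] If in (ii) $\int_{B_\rho}\eta^n$ grows at most polynomially, then $\int_{\{\vp<0\}}\eta^n\leq\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=-\vp$ and $\Gamma_i=\eta^i\wedge\eta_\vp^{n-1-i}$. For a cut-off function $\chi$ and an increasing function $h$, integration by parts and the Cauchy-Schwarz inequality give
\begin{equation}\label{parts}
\int\chi^2h(w)(\eta-\eta_\vp)\wedge\Gamma_i\leq\int\frac{h^2}{h'}(w)\,d\chi\wedge d^c\chi\wedge\Gamma_i .
\end{equation}
A cut-off of width $\delta$ can be chosen with $d\chi\wedge d^c\chi\leq C\delta^{-2}\eta$.

(i) With $h=w-2t$ we get
\[
\int\chi^2\eta_\vp\wedge\Gamma_i\leq2\int\chi^2\eta\wedge\Gamma_i+4t\int d\chi\wedge d^c\chi\wedge\Gamma_i .
\]
Apply this at most $n$ times, with cut-offs of width $\delta/n$.

(ii) Let $I_j(\rho)=\max_i\int_{B_\rho}(w/t)^j\eta^i\wedge\eta_\vp^{n-i}$. Take $h=w^j$ and width $\sqrt t$. Summing \eqref{parts} telescopically in $i$ gives
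\[
I_j(\rho)\leq\mu+\frac Cj\,I_{j+1}(\rho+\sqrt t),\qquad j\geq1 .
\]
Iterate from $j=1$ to $N$, and bound the last term by (i). This bounds $I_1(\rho)$ by the right side of (ii).

(iii) Letting $N\to\infty$, we get $I_2(\infty)\leq I_1(\infty)\leq C\mu$. Take $h=w/(w+\ve)$, so that $h^2/h'=w^2/\ve$. Then
\[
\int_{B_\rho}h(w)\eta^n\leq\mu+C\ve^{-1}\delta^{-2}t^2I_2(\infty).
\]
Let $\delta\to\infty$, then $\rho\to\infty$, then $\ve\to0$.
\end{proof}

\begin{lemma}\label{envelope}
Let $f\geq0$ be continuous with compact support, let $G\subset M$ be open (possibly empty), and let $\ve,t>0$. Among the bounded $\eta$-psh functions with
\[
\vp\leq0\ \text{on $M$},\qquad\vp\leq-t\ \text{on $G$},\qquad\eta_\vp^n\geq e^{\ve\vp}f\omega^n,
\]
there is a largest one. It satisfies $\eta_\vp^n=e^{\ve\vp}f\omega^n$ on $\{\vp<0\}\setminus\ov G$.
\end{lemma}

\begin{proof}
This is Perron's method. The family contains all very negative constants. It is stable under maxima and regularized increasing limits, so it contains its regularized supremum $\vp$.

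The set $\{\vp<0\}\setminus\ov G$ is open. On a small coordinate ball in it, solve the equation with boundary values $\vp$. To do so, use \cite{Cegrell84} for continuous boundary data and take a decreasing limit. The solution is at least $\vp$ by the comparison principle. It is negative if the ball is small, since a local potential of $\eta$ then has small oscillation. Gluing it to $\vp$ gives a member of the family, so it equals $\vp$.
\end{proof}

\begin{proposition}\label{doubling}
There is $D=D(n)$ such that $|B_{2\rho}(x)|\leq D|B_\rho(x)|$ for all $x$ and $\rho$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{envelope} with $\eta=\omega$, $f=0$, $G=B_{\rho/2}(x)$ and $t=40\rho^2$. Then $-t\leq\vp\leq0$. Lemma \ref{three circle} at the radii $\rho/4$, $2\rho$, $4\rho$ gives $\vp\leq-\rho^2$ on $B_{2\rho}(x)$. Lemma \ref{mass} (i) gives $\mu\leq C|B_\rho(x)|$. By Lemma \ref{mass} (ii), there is $C_0=C_0(n)$ with
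\begin{equation}\label{doubling eqn}
|B_{2\rho}(x)|\leq C_0|B_\rho(x)|+\frac{C_0^N}{N!}|B_{(7N+9)\rho}(x)|
\end{equation}
for all $x,\rho,N$. Put $D=C_0+4^n+1$. Choose $N$ with $C_0^ND^{32(7N+9)}\leq N!$, and put $\Lambda=2(7N+9)$.

Let $\sigma(x)$ be the supremum of all $s$ such that the claimed inequality holds at $x$ for every $\rho\leq s$. It has a positive lower bound on compact sets. Suppose it is finite somewhere, and take $x$ from Lemma \ref{picking}. The inequality fails at $x$ for some $\rho\in[\sigma(x),2\sigma(x)]$.

Put $s=\sigma(x)/8$. For $s\leq R\leq\Lambda\sigma(x)$, take a maximal $2s$-separated set $\{y_i\}$ in $\ov B_{R-s}(x)$. The balls $B_s(y_i)$ are disjoint subsets of $B_R(x)$, and the balls $B_{4s}(y_i)$ cover $B_{R+s}(x)$. Since $\sigma(y_i)>2s$, we get $|B_{R+s}(x)|\leq D^2|B_R(x)|$. As $\rho\leq16s$, it follows that
\[
|B_{(7N+9)\rho}(x)|\leq D^{32(7N+9)}|B_\rho(x)| .
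\]
Now \eqref{doubling eqn} gives $|B_{2\rho}(x)|\leq(C_0+1)|B_\rho(x)|$, a contradiction.
\end{proof}

\subsection{Concentration of mass}

\begin{lemma}\label{sweeping}
Let $\eta=\omega+a\,dd^cu$, where $a\geq0$ and $u\in\L$ is smooth and non-negative. Let $K$ be compact and $\ve>0$. Let $f\geq0$ be continuous with compact support, and suppose $\int f\omega^n<\int_K\eta^n$. Then there is a bounded $\eta$-psh function $\vp\leq0$ with
\[
\max_K\vp=0,\qquad\eta_\vp^n\geq e^{\ve\vp}f\omega^n .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{mass} (i) with background $\omega$ to $au$ minus a constant. With Proposition \ref{doubling}, this shows that $\int_{B_\rho}\eta^n$ grows at most polynomially. Take $\vp$ from Lemma \ref{envelope} with $G=\emptyset$. Lemma \ref{mass} (iii) gives $\int_{\{\vp<0\}}\eta^n\leq\int f\omega^n$, so $K\not\subset\{\vp<0\}$.
\end{proof}

\begin{proposition}\label{Bishop}
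For all $x$ and $\rho$, we have $|B_\rho(x)|\leq\pi^n\rho^{2n}$.
\end{proposition}

\begin{proof}
Rescale so that $\rho=1$. Let $g\geq0$ be a continuous top degree form with compact support in $\C^n$ and $\int g<|B_1(x)|$. Take normal holomorphic coordinates $z$ at $x$. Apply Lemma \ref{sweeping} with $\eta=\omega$, $K=\ov B_1(x)$ and $f\omega^n=(z/\ve)^*g$. By \eqref{slope omega},
\[
\vp-m_\vp(x,\ve)\leq2\log^+(r_x/\ve),\qquad 0\geq m_\vp(x,\ve)\geq2\log\ve .
\]
Along a sequence $\ve\to0$, the functions $\vp(\ve z)-m_\vp(x,\ve)$ therefore converge in $L^1_{\rm loc}$ and a.e.\ to a psh function $U\leq2\log^+|z|$. Also $\ve\vp(\ve z)\to0$ a.e. Lemma \ref{ac lemma} gives $\theta_U^n\geq g$, and hence $\int g\leq\pi^n$.
\end{proof}

Since $2e^{3/2}<9$, we can fix absolute constants
\[
\vartheta_0=1-\frac1{2e^{3/2}}<\vartheta_1<\vartheta_2<\frac89 .
\]
The hypotheses \eqref{V} and \eqref{D} are used only through the following proposition.

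\begin{proposition}\label{weights}
Assume \eqref{V} or \eqref{D}. Let $f\geq0$ be bounded and measurable, with compact support and $\int f\omega^n<\vartheta_2\pi^n$. Then there is $\psi\in\L$ with $\theta_\psi^n\geq f\omega^n$.
\end{proposition}

\begin{proof}
By \eqref{slope}, the set $\{\psi\in\L:m_\psi(p_0,1)=0\}$ is relatively compact in $\L$ for the $L^1_{\rm loc}$ topology. By Lemma \ref{ac lemma} (ii), we may therefore assume that $f$ is continuous.

\step{Case 1}{\eqref{V} holds.}

There is a sequence $R\to\infty$ with $|B_R(p_0)|>R^{2n}\int f\omega^n$. Apply Lemma \ref{sweeping} to $R^{2n}f$, with $\eta=\omega$, $K=\ov B_R(p_0)$ and $\ve=R^{-3}$. Put $\psi_R=R^{-2}(\vp-m_\vp(p_0,1))$. By \eqref{slope omega},
\[
\psi_R\leq2\log^+r_{p_0},\qquad|m_\vp(p_0,1)|\leq2R^2\log R .
\]
A subsequence of $\psi_R$ converges in $L^1_{\rm loc}$ and a.e.\ to some $\psi\in\L$, and $\ve\vp\to0$ a.e. Since $(R^{-2}\omega+dd^c\psi_R)^n\geq e^{\ve\vp}f\omega^n$, Lemma \ref{ac lemma} finishes this case.

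\step{Case 2}{\eqref{D} holds.}

Take coordinates $z$ at $p_0$, and give $z_i$ rationally independent weights $w_i\in(1,1+\frac1{d+1})$. Choose a basis $\{f_\alpha\}_{\alpha\in S}$ of $\O_d(M)$ such that $f_0=1$ and $z^\alpha$ is the term of least weight in $f_\alpha$. Vanishing orders are at most $d$, so $|\alpha|\leq d$ on $S$. The functions
\[
u_t=\frac1d\log\sum_{\alpha\in S}t^{-2\langle w,\alpha\rangle}|f_\alpha|^2
\]
are smooth, non-negative and in $\L$. As $t\to0$, $u_t(t^{w_1}z_1,\ldots,t^{w_n}z_n)$ converges locally smoothly on $\C^n$ to $d^{-1}\log\sum|z^\alpha|^2$. The Monge-Amp\`ere mass of this toric function is $\pi^nn!\,d^{-n}\vol(\conv S)$. By Lemma \ref{lattice}, it exceeds $\vartheta_2\pi^n$ if $d_0(n)$ is large. So $\int_K(dd^cu)^n>\vartheta_2\pi^n$ for some $u=u_t$ and some compact $K$.

Apply Lemma \ref{sweeping} to $R^{2n}f$, with $\eta=\omega+R^2dd^cu$ and $\ve=R^{-3}$. The function $\psi_R=u+R^{-2}\vp$ is at most $u$, with equality at a point of $K$. We conclude as in Case 1.
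\end{proof}

\subsection{Mean value inequality}

\begin{proposition}\label{Remez}
For every psh function $\psi$ on $M$, every ball $B=B_\rho(x_0)$ and every $q\geq1$,
\[
\Big(\fint_B\big(m_\psi(x_0,\rho)-\psi\big)^q\Big)^{1/q}\leq C(n,q)\big(m_\psi(x_0,8\rho)-m_\psi(x_0,\rho)\big).
\]
\end{proposition}

\begin{proof}
Constants may depend on $q$. Write $m=m_\psi$ and $N=m(x_0,8\rho)-m(x_0,\rho)$. Put $\nu(x,s)=m(x,2s)-m(x,s)$. By Lemma \ref{three circle}, $\nu$ is non-decreasing in $s$. For $x\in B_{2\rho}(x_0)$ and $s\leq\rho$, we have $\nu(x,s)\leq\nu(x,3\rho)\leq N$.

For any $x$ and any $x'\in B_{2s}(x)$,
\[
\nu(x,s)\leq\nu(x,4s)\leq m(x',16s)-m(x',2s)\leq3\nu(x',8s).
\]
Let $y$ be a maximum point of $\psi$ in $\ov B_s(x)$. For $x'\in B_{s/30}(y)$, convexity gives
\[
\nu(x',s/30)\leq m(x,\tfrac{11}{10}s)-m(x,s)\leq\tfrac16\nu(x,s).
\]
By Proposition \ref{doubling}, these two inequalities imply
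\[
\nu(x,s)^q\leq C\fint_{B_{2s}(x)}\big(\nu(\cdot,8s)^q-\nu(\cdot,s/30)^q\big),
\]
where the integrand is non-negative.

Put $a(s)=\int_{B_{\rho+s}(x_0)}\nu(\cdot,s)^q$. Integrate the last inequality over $x\in B_{\rho+s/30}(x_0)$, and use Fubini's theorem and doubling. This gives
\[
a(s/30)\leq C\big(a(8s)-a(s/30)\big).
\]
Hence $a(s)\leq C(s/\rho)^cN^q|B|$ for $s\leq\rho$. Finally, for $x\in B$,
\[
0\leq m(x_0,\rho)-\psi(x)\leq m(x,2\rho)-\psi(x)=\sum_{j\geq0}\nu(x,2^{-j}\rho),
\]
and Minkowski's inequality completes the proof.
\end{proof}

\begin{proposition}\label{mean value}
Assume \eqref{V} or \eqref{D}. Then $|B_\rho(x)|\geq c\rho^{2n}$ for all $x$ and $\rho$. Every locally Lipschitz subharmonic function $h\geq0$ satisfies
\[
\sup_{B_{\rho/2}(x)}h\leq C\fint_{B_\rho(x)}h .
\]
\end{proposition}

\begin{proof}
Let $B=B_\rho(x)$ and $q=2+1/n$. Let $v\geq0$ be a non-zero Lipschitz function with compact support in $B$, and put $f=v^q/\int v^q$. Take $\psi$ from Proposition \ref{weights}, normalized by $m_\psi(x,\rho)=-1$. The arithmetic-geometric mean inequality gives $\Delta\psi\geq4nf^{1/n}$ as measures. Testing this against $v^2/|\psi|$, after truncating $\psi$, gives the Hardy inequality
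\[
\int\frac{v^{2+q/n}}{|\psi|}\leq\Big(\int v^q\Big)^{1/n}\int|\nabla v|^2 .
\]
Let $\lambda=q/(2+q/n)<1$. By H\"older's inequality, Proposition \ref{Remez} and \eqref{slope},
\[
\int v^q\leq\Big(\int\frac{v^{2+q/n}}{|\psi|}\Big)^\lambda\Big(\int_B|\psi|^{\frac\lambda{1-\lambda}}\Big)^{1-\lambda}\leq C|B|^{1-\lambda}\Big(\int\frac{v^{2+q/n}}{|\psi|}\Big)^\lambda .
\]
Since $1/\lambda-1/n=2/q$, we obtain
\[
\Big(\fint_Bv^q\Big)^{2/q}\leq C|B|^{1/n}\fint_B|\nabla v|^2 .
\]
Taking $v=(\rho/2-r_x)^+$ and using doubling gives $|B|\geq c\rho^{2n}$. By Proposition \ref{Bishop}, we may replace $|B|^{1/n}$ by $\pi\rho^2$. This is a scale invariant Sobolev inequality on every ball. Together with doubling, it gives the mean value inequality by Moser iteration \cite{SC02}.
\end{proof}

\section{Holomorphic maps of slow growth}\label{Koebe section}

This section uses only Lemmas \ref{three circle} and \ref{picking}. Fix $d\in[1,3/2)$; constants may depend on $d$. For a holomorphic map $F:M\to\C^n$ and a linear form $\ell$ on $\C^n$, put
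\[
\|\ell\|_{x,s}=\max_{\ov B_s(x)}|\ell(F-F(x))| .
\]
By Lemma \ref{three circle}, $\|\ell\|_{x,s}/s$ is non-decreasing in $s$.

\begin{definition}
Let $0<R\leq\infty$. The map $F$ has order $d$ on $(y,R)$ if, for all $\ell\neq0$ and $x\in B_R(y)$, the function $s^{-d}\|\ell\|_{x,s}$ is positive and non-increasing on $(0,R)$.
\end{definition}

\begin{theorem}\label{Koebe}
There is $A=A(n,d)\geq4$ with the following property. If $F$ has order $d$ on $(y,R)$ and $A^2(1+T)\rho\leq R$, then there is an $(A,T)$-chart at $(y,\rho)$. If $R=\infty$, then $F$ is a biholomorphism onto $\C^n$ and $r_y/(1+|F|)$ is bounded.
\end{theorem}

\begin{proof}
No function $\ell(F-F(x))$ with $\ell\neq0$ vanishes to second order at $x\in B_R(y)$. So $F$ is a local biholomorphism there. For $x,x'\in B_R(y)$ with $r_x(x')\leq s<R/2$,
\begin{equation}\label{centers}
\|\ell\|_{x',s}\leq2\|\ell\|_{x,2s}\leq8\|\ell\|_{x,s}.
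\end{equation}
Let $|\cdot|_{x,s}$ be the norm on $\C^n$ dual to $\|\cdot\|_{x,s}$.

\step{Step 1}{There is $a>0$ such that, for $x\in B_{R/2}(y)$ and $s\leq R/4$,
\[
F(B_s(x))\supset\{w:|w-F(x)|_{x,s}<a\}.
\]}

Rescale so that $s=1$. Choose a Hermitian norm with $|w|\leq|w|_{x,1}\leq C|w|$. Let $\ell$ be a unit form for this norm, $x'\in B_1(x)$ and $t\leq1$. By \eqref{centers},
\[
ct^d\leq\|\ell\|_{x',t}\leq8t .
\]
Put $g=\ell(F-F(x'))$ and $b=\max_{\ov B_t(x')}\mathrm{Re}\,g>0$. The function $g/(2b-g)$ vanishes at $x'$ and has modulus at most $1$ on $B_t(x')$. By Lemma \ref{three circle}, its modulus is at most $1/2$ on $\ov B_{t/2}(x')$. So $|g|\leq2b$ there, and $b\geq c_1t^d$ for a constant $c_1\leq1$.

Now let $w\in\C^n$ with $0<\delta=|w-F(x')|\leq1$. Take $\ell=\langle\cdot,w-F(x')\rangle/\delta$, and define $t$ by $64t^{2-d}=c_1\delta$. At a point $x''\in\ov B_t(x')$ where $b$ is attained, $\delta'=|w-F(x'')|$ satisfies
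\[
\delta'^2\leq\delta^2-2c_1\delta t^d+64t^2=\delta^2-c_1\delta t^d .
\]
Thus $\delta-\delta'\geq c_1t^d/2$. Put $\gamma=(d-1)/(2-d)$, which is less than $1$ because $d<3/2$. Then
\[
t\leq C(\delta-\delta')\delta^{-\gamma}\leq C\int_{\delta'}^\delta\tau^{-\gamma}d\tau .
\]
Start at $x$ with $\delta<a$ and repeat this move. The total length is at most $Ca^{1-\gamma}$, which is less than $1/2$ for small $a$. So the points converge in $B_1(x)$. If the process does not stop, the lengths $t$, and hence the errors $\delta$, tend to zero. In either case the limit is mapped to $w$.

\step{Step 2}{There is $a'\in(0,1/4)$ such that $F$ is injective on $B_{a'R}(y)$.}

Choose $\Lambda$ so large that $N=\lfloor200\Lambda^{1/2}/a\rfloor+1$ satisfies $N+5<\Lambda$. Put $a'=(100\Lambda)^{-1}$. Let $\iota(x)$ be the supremum of the radii of balls about $x$ on which $F$ is injective. Suppose $\iota(y)<a'R$. Take $x$ from Lemma \ref{picking}, and rescale so that $\iota(x)=4$. By the choice of $a'$, Step 1 and \eqref{centers} apply to all balls below.

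Let $x'\in B_\Lambda(x)$. Then $F$ is injective on $B_1(x')$. By Step 1, it has an inverse branch on $\{|w-F(x')|_{x',1}<a\}$ with values in $B_1(x')$. Also
\[
\|\ell\|_{x,1}\leq\Lambda^{-1}\|\ell\|_{x,\Lambda}\leq8\Lambda^{-1}\|\ell\|_{x',\Lambda}\leq8\Lambda^{1/2}\|\ell\|_{x',1},
\]
so $|w|_{x',1}\leq8\Lambda^{1/2}|w|_{x,1}$. Consider a segment of $|\cdot|_{x,1}$-length at most $25$ that starts at the image of a point of $B_5(x)$. Divide it into $N$ equal pieces and lift them in turn. Each lift moves by less than $1$, so the whole segment lifts within $B_\Lambda(x)$.

There are $x_1\neq x_2$ in $B_5(x)$ with $F(x_1)=F(x_2)$. Join them by a path in $B_5(x)$. Contract its image to $F(x_1)$ along segments, whose lengths are at most $2\cdot5^d<25$. All these segments lift, so by the monodromy theorem the contraction lifts continuously. We obtain a path from $x_1$ to $x_2$ in a discrete fiber, which is impossible.

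\step{Step 3}{Construct the chart.}

Choose affine coordinates $z$ on $\C^n$, centered at $F(y)$, with
\[
|z(w)|\leq|w-F(y)|_{y,\rho}\leq C|z(w)| .
\]
Then $|z\circ F|\leq1$ on $\ov B_\rho(y)$. Given $w$ with $|z(w)|<T$, put $s=A\rho(1+|z(w)|)$. For large $A$, we have $s\leq a'R$ and
\[
|w-F(y)|_{y,s}\leq(\rho/s)|w-F(y)|_{y,\rho}\leq C/A<a .
\]
By Steps 1 and 2, $w$ has exactly one preimage in $B_{a'R}(y)$, and it lies in $B_s(y)$. So $z\circ F$ is the required chart. When $R=\infty$, this applies for every $T$ and gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{low degree thm}]
We may assume $d\geq1$. Choose $f_1,\ldots,f_n\in\O_d(M)$ linearly independent modulo constants. By Lemma \ref{three circle}, $F=(f_1,\ldots,f_n)$ has order $d$ on $(p_0,\infty)$. By Theorem \ref{Koebe}, it is a biholomorphism, and a function of polynomial growth on $M$ has polynomial growth in $|F|$. Liouville's theorem on $\C^n$ completes the proof.
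\end{proof}

\section{Holomorphic $n$-forms}\label{forms section}

In this section and the next, we assume \eqref{V} or \eqref{D}.

\subsection{An integrability lemma on $\C^n$}

The constant $8/9$ comes from the following lemma. Let $\Sigma=\{X\in[0,1]^{n+1}:\sum X_i=1\}$, with vertices $e_0,\ldots,e_n$. Put
\[
\kappa=n+\tfrac32,\qquad b_i=(\tfrac12,1,\ldots,1)+e_i,\qquad 0\leq i\leq n .
\]

\begin{lemma}\label{convex}
Let $\vartheta>\vartheta_0$. A convex set $K\subset\Sigma$ with $\vol(K)\geq\vartheta\vol(\Sigma)$ contains a ball in $\Sigma$ about each point $b_i/\kappa$, with radius depending only on $n$ and $\vartheta$.
\end{lemma}

\begin{proof}
By separation, it suffices to show that every half-space $\{\langle v,X\rangle\geq0\}$ with $\langle v,b_i\rangle=0$ contains at least the fraction $1-\vartheta_0$ of $\Sigma$.

Let $\xi_0,\ldots,\xi_n$ be independent exponential random variables of mean $1$. Since $\xi/\sum\xi_j$ is uniform on $\Sigma$, the fraction equals $\mathbb{P}(\langle v,\xi\rangle\geq0)$. Condition on the event $\{\xi_0\geq\frac12\}$ if $i=0$, and on $\{\xi_i\geq\xi_0+\frac12\}$ if $i\geq1$. These events have probabilities $e^{-1/2}$ and $\frac12e^{-1/2}$. In both cases the conditional density is log-concave with barycenter $b_i$. By Theorem \ref{Grunbaum}, the fraction is at least $\frac12e^{-3/2}$.
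\end{proof}

\begin{lemma}\label{integrability}
There is $p=p(n)>1$ with the following property. Let $U$ and $u$ be as in Theorem \ref{DX}, and suppose $\int(dd^cU)^n\geq\vartheta_1\pi^n$. Then
\[
G=e^{-\kappa u}|x_0|^{-1}\in L^p(\CP^n).
\]
\end{lemma}

\begin{proof}
Give $x_0,\ldots,x_n$ rationally independent weights $w_i$. Choose a basis $\{P_\alpha\}_{\alpha\in S}$ of $W_m$ such that $x^\alpha$ is the term of least weight in $P_\alpha$. By Theorem \ref{DX} and Lemma \ref{lattice}, for large $m$ the set $K=\conv(S/m)$ fills at least the fraction $(\vartheta_0+\vartheta_1)/2$ of $\Sigma$. Put
\[
Q_t(x)=\sum_{\alpha\in S}t^{-2\langle w,\alpha\rangle}|P_\alpha(t^{w_0}x_0,\ldots,t^{w_n}x_n)|^2,\qquad G_t=Q_t^{-\kappa/m}|x_0|^{-1}.
\]
As $t\to0$, $Q_t$ converges to $Q_0=\sum|x^\alpha|^2$.

For $q\geq1$, let $a=q(n+2)-n-1$ and $b_i(q)=(1-\frac q2,1,\ldots,1)+ae_i$. The entries of $b_i(q)$ sum to $q\kappa$, and $b_i(1)=b_i$. Since $\sum_i|x_i|^{2a}$ is bounded below on the sphere, the substitution $\tau_j=\log|x_j|^2$ gives
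\[
\int_{\CP^n}G_0^q\leq C(n,q)\sum_i\int_{\R^{n+1}/\R(1,\ldots,1)}\exp\Big(\langle b_i(q),\tau\rangle-q\kappa\max_{X\in K}\langle X,\tau\rangle\Big)d\tau .
\]
This is finite if every $b_i(q)/(q\kappa)$ is interior to $K$. By Lemma \ref{convex}, that holds for $q=p^3$ with some $p=p(n)>1$.

Apply Theorem \ref{DK} to the psh functions $-p^2\log G_t$ near the unit sphere of $\C^{n+1}$. It gives $G_t\in L^{p^2}(\CP^n)$ for some $t>0$. After a diagonal linear change of coordinates, $G_t$ is comparable to $G_1$. So $G_1\in L^{p^2}$. Finally,
\[
G=(Q_1e^{-mu})^{\kappa/m}G_1,
\]
and $Q_1e^{-mu}$ is integrable. For large $m$, H\"older's inequality gives $G\in L^p$.
\end{proof}

\subsection{Existence of forms}

In this subsection, constants may depend on $A$. We do not yet know that $M$ has no compact curves, so we cannot ask for a strictly psh weight. The next lemma is a substitute.

\begin{lemma}\label{positivity}
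Let $z$ be an $(A,T)$-chart at $(y,\rho)$, and let $2\leq L\leq T/5$. Put $\zeta=z/L$ and $\beta=dd^c|\zeta|^2$. There are a psh function $\Psi$ on $M$ and a measurable function $\tau\geq1$ on $E_0=\{|\zeta|\leq2\}$ such that
\[
0\leq\Psi\leq C\log L+2\log^+(r_y/\rho),\qquad\theta_\Psi\geq c(\log L)^{1-n}\tau^{-1}\beta\ \text{ on $E_0$},
\]
and $\int_{E_0}\tau^q\beta^n\leq C(n,q)$ for every $q<\infty$.
\end{lemma}

\begin{proof}
In this proof, sets are measured by $\beta^n$, normalized so that $E_0$ has measure $1$. We construct sets $E_0\supset E_1\supset\cdots$, with $E_j$ of measure $2^{-j}$.

Given $E_j$, Proposition \ref{weights} gives $\psi\in\L$ with $\theta_\psi^n\geq c2^j\beta^n$ on $E_j$. Normalize it by $m_\psi(y,\rho)=0$. By \eqref{slope}, $\psi\leq2\log^+(r_y/\rho)$. So $\psi\leq C\log L$ on $\{|\zeta|<5\}$, while $\max_{|\zeta|\leq1/2}\psi\geq0$. The uniform exponential integrability of psh functions \cite[Theorem 4.4.5]{Hormander90} gives $\int_{E_0}e^{-c\psi/\log L}\beta^n\leq C$. Hence, with $t_j=C(j+1)\log L$, the set $E_0\cap\{\psi<-t_j\}$ has measure at most $2^{-j-2}$.

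Put $\psi_j=\log(1+e^{\psi+t_j})$. Then $0\leq\psi_j\leq Ct_j$ on $\{|\zeta|<5\}$. The Chern-Levine-Nirenberg inequality and Lemma \ref{ac lemma} (iii) give
\[
\int_{E_0}\theta_{\psi_j}^{n-1}\wedge\beta\leq Ct_j^{n-1}.
\]
Also $\theta_{\psi_j}\geq\frac12\theta_\psi$ on $\{\psi\geq-t_j\}$. So there is $E_{j+1}\subset E_j$ of measure $2^{-j-1}$ such that, on $E_j\setminus E_{j+1}$,
\[
\theta_{\psi_j}^n\geq c2^j\beta^n,\qquad\theta_{\psi_j}^{n-1}\wedge\beta\leq C2^jt_j^{n-1}\beta^n .
\]
The quotient bounds the least eigenvalue: $\theta_{\psi_j}\geq ct_j^{1-n}\beta$ on this set. Now take $\Psi=\sum_j(j+2)^{-3}\psi_j$, and $\tau=(j+2)^{n+2}$ on $E_j\setminus E_{j+1}$.
\end{proof}

Fix $\delta\in(0,1/4)$ with $1+4\delta<p$, and put
\[
k=n+\tfrac12-\delta .
\]
Write $dz=dz_1\wedge\cdots\wedge dz_n$ and $z_0=1$. Recall that the $L^2$-norm of an $(n,0)$-form over a given set does not depend on the metric.

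\begin{proposition}\label{existence}
Given $A\geq4$, there are $T$ and $C_*$, depending on $M$ and $A$, with the following property. For every $(A,T)$-chart $z$ at any $(y,\rho)$, there are holomorphic $n$-forms $s_0,\ldots,s_n$ on $M$ with
\begin{equation}\label{jets}
|s_i/dz-z_i|\leq(100n)^{-1}\quad\text{on $\{|z|\leq2\}$},\qquad0\leq i\leq n,
\end{equation}
such that, for all $R\geq1$ and $1\leq i\leq n$,
\begin{equation}\label{growth}
\int_{B_{R\rho}(y)}|s_0|^2\leq C_*R^{2k},\qquad\int_{B_{R\rho}(y)}|s_i|^2\leq C_*R^{2k+2}.
\end{equation}
\end{proposition}

\begin{proof}
Otherwise, for each large $j$ there is an $(A,j)$-chart, at some $(y_j,\rho_j)$, for which no such forms exist with $C_*=j$.

\step{Step 1}{Choose the weights.}

Fix a bounded top degree form $g\geq0$ on the unit ball of $\C^n$, with $\vartheta_1\pi^n<\int g<\vartheta_2\pi^n$. Proposition \ref{weights} gives $\psi_j\in\L$ with $\theta_{\psi_j}^n\geq g$ in the $j$-th chart and $m_{\psi_j}(y_j,\rho_j)=0$. In the chart,
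\[
\psi_j\leq2\log\big(A(1+|z|)\big),\qquad\max_{|z|\leq1}\psi_j\geq0 .
\]
A subsequence converges in $L^1_{\rm loc}(\C^n)$ and a.e.\ to a psh function $U$ with $\theta_U^n\geq g$.

Replace $\psi_j$ and $U$ by $\log(e^{\psi_j}+b)$ and $\log(e^U+b)$, where $b\in(0,1)$ is small. By Lemma \ref{ac lemma} (iii), the new $U$ satisfies the hypotheses of Lemma \ref{integrability}. The convergence is now locally bounded, and
\[
\log b\leq\psi_j\leq1+2\log^+(r_{y_j}/\rho_j)\quad\text{on $M$}.
\]
From now on, constants may depend on $U$, but not on $j$ or on the numbers $L$ and $\ve$ below.

\step{Step 2}{Estimate the weights on a large annulus.}

Fix $i$. Let $a=0$ if $i=0$, and $a=1$ otherwise. Put $\lambda=k+a-\delta$. Since $u$ is bounded above,
\[
(1+|z|^2)^{n+1+a}e^{-\lambda U}=e^{-\lambda u}|x_0|^{-1-4\delta}\leq CG^{1+4\delta}.
\]
This function lies in $L^q(\CP^n)$ with $q=p/(1+4\delta)>1$. On $\mathcal{A}_L=\{L\leq|z|\leq2L\}$, the Fubini-Study measure is comparable to $L^{-2}$ times the normalized Lebesgue measure. Put $\gamma=2-2/q>0$. For each $L$ and all large $j$, we get the following bound on the Lebesgue average:
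\begin{equation}\label{annulus}
L^{2n+2a}\Big(\fint_{\mathcal{A}_L}e^{-q\lambda\psi_j}\Big)^{1/q}\leq CL^{-\gamma}.
\end{equation}

\step{Step 3}{Solve the $\dbar$-equation.}

Let $\chi$ be a fixed cut-off function of $\zeta=z/L$, equal to $1$ on $\{|\zeta|\leq1\}$ and supported in $\{|\zeta|<2\}$. Take $\Psi$ from Lemma \ref{positivity} in the $j$-th chart, and put $\Phi=\lambda\psi_j+\ve\Psi$ with $0<\ve<\delta$. Then
\[
|\dbar\chi|^2_{\theta_\Phi}\leq C\ve^{-1}(\log L)^{n-1}\tau .
\]
By Theorem \ref{L2}, H\"older's inequality and \eqref{annulus}, we can solve $\dbar v=\dbar\chi\wedge z_i\,dz$ with
\[
\int_M|v|^2e^{-\Phi}\leq C\ve^{-1}(\log L)^{n-1}L^{-\gamma}.
\]
On $\{|z|\leq3\}$, the form $v$ is holomorphic and $\Phi\leq C+C_1\ve\log L$. Fix $\ve$ with $C_1\ve<\gamma/2$, and then fix $L$ large. Then $v$ is as small as we wish in $L^2(\{|z|\leq3\})$, so $s_i=\chi z_i\,dz-v$ satisfies \eqref{jets}.

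The integral $\int_M|s_i|^2e^{-\Phi}$ is bounded independently of $j$, and
\[
\Phi\leq C\log L+2(k+a)\log^+(r_{y_j}/\rho_j).
\]
So \eqref{growth} holds with a constant independent of $j$. This is a contradiction for large $j$.
\end{proof}

\subsection{Triviality of the canonical bundle}

\begin{lemma}\label{unique}
The norm of a holomorphic $n$-form on $M$ is subharmonic. The forms $s_0$ that Proposition \ref{existence} gives for different charts are proportional, and they have no zeros.
\end{lemma}

\begin{proof}
Work in a unitary frame, and put $\mathrm{Sc}=\sum_i\Ric_{i\bar i}$. For a standard complex Gaussian vector $v$, Wick's formula gives
\[
0\leq\mathbb{E}\big[R(v,\ov v,v,\ov v)\big]=2\mathrm{Sc},\qquad0\leq\mathbb{E}\big[R(v,\ov v,v,\ov v)|v_1|^2\big]=2\mathrm{Sc}+4\Ric_{1\bar1}.
\]
So $\mathrm{Sc}\geq0$ and $\Ric+2\mathrm{Sc}\cdot\mathrm{Id}\geq0$. These are the curvature terms in the Bochner formulas for holomorphic sections of $K_M$ and of $\Omega^1_M\otimes K_M^2$. Hence the norms of such sections are subharmonic. Moreover $\Delta|s|^2\geq2|\nabla s|^2$ for a holomorphic $n$-form $s$, which gives
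\[
\int_{B_R}|\nabla s|^2\leq CR^{-2}\int_{B_{2R}}|s|^2 .
\]

Let $s,s'$ be holomorphic $n$-forms with $\int_{B_R}(|s|^2+|s'|^2)=O(R^{2k})$. Their Wronskian $W=\nabla s'\otimes s-\nabla s\otimes s'$ is a holomorphic section of $\Omega^1_M\otimes K_M^2$. By the Cauchy-Schwarz inequality, $\int_{B_R}|W|=O(R^{2k-1})$. Proposition \ref{mean value} gives, at every point $x$,
\[
|W|(x)=O(R^{2k-1-2n})=O(R^{-2\delta})\quad\text{as $R\to\infty$}.
\]
So $W=0$, and $s,s'$ are proportional. Every point is the center of a chart, and by \eqref{jets} the corresponding $s_0$ does not vanish there.
\end{proof}

\section{Proof of Theorems \ref{volume thm} and \ref{dimension thm}}\label{proof section}

In this section put $d=\frac32-\frac\delta2$. Take $A=A(n,d)$ from Theorem \ref{Koebe}, and then $T$ and $C_*$ from Proposition \ref{existence}. Constants may depend on these numbers. Call $(y,\rho)$ \emph{regular} if there is an $(A,T)$-chart at $(y,\rho)$. By Lemma \ref{unique}, each such chart gives a holomorphic map
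\[
F=(s_1/s_0,\ldots,s_n/s_0):M\to\C^n .
\]
It remains to control the growth of $F$, which requires a lower bound for $s_0$.

\begin{proposition}\label{improvement}
For every $R_0\geq3A$ there is $\Lambda$ with the following property. If $(x,\rho)$ is regular for all $x\in B_{\Lambda\rho}(y)$, then the map $F$ given by a chart at $(y,\rho)$ has order $d$ on $(y,R_0\rho)$.
\end{proposition}

\begin{proof}
Rescale so that $\rho=1$. Balls without a marked center are centered at $y$. Let $\ell$ be a linear form of Euclidean norm $1$, and put $g=\ell(F)$. By \eqref{jets}, $g$ has oscillation at least $1$ on $\{|z|\leq1\}\subset B_{3A}$. The constants below do not depend on $\ell$ or $\Lambda$.

\step{Step 1}{$|F|\leq CR^{2k+1}$ on $B_R$ for $1\leq R\leq\Lambda$.}

Let $x\in B_R$. Let $z'$ be a chart at $(x,1)$, with first form $s_0'$. By Lemma \ref{unique}, $s_0=\lambda s_0'$ for a constant $\lambda$. By \eqref{jets} and \eqref{growth},
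\[
c\leq\int_{B_{3A}}|s_0|^2\leq|\lambda|^2\int_{B_{R+3A}(x)}|s_0'|^2\leq C|\lambda|^2R^{2k}.
\]
The Euclidean mean value inequality in the chart $z'$ gives
\[
|\lambda|^2|F(x)|^2\leq C\sum_{i\geq1}\int_{\{|z'|\leq1\}}|s_i|^2\leq CR^{2k+2}.
\]
These two inequalities prove the claim.

\step{Step 2}{For large $\Lambda$, there is $R\geq\Lambda^{1/4}$ with $|g|\leq CR^{3/2-\delta}$ on $B_R$.}

Put $m(R)=m_{\log|g|}(y,R)$. We have $m(3A)\geq-C$, and $m(\Lambda)\leq C\log\Lambda$ by Step 1. Convexity gives
\begin{equation}\label{index}
m(8R)-m(R)\leq C\quad\text{for $3A\leq R\leq\Lambda^{1/2}$}.
\end{equation}
Put $\mu(R)=\sup_{B_R}|s_0|$. For $R\geq3A$, Propositions \ref{Bishop} and \ref{mean value} give
\begin{equation}\label{pointwise}
c\leq\mu(R)\leq CR^{1/2},\qquad\sup_{B_R}|gs_0|\leq CR^{k+1-n}=CR^{3/2-\delta}.
\end{equation}
There is $R\in[\Lambda^{1/4},\Lambda^{1/2}]$ with $\mu(R)\leq4\mu(R/2)$. Otherwise $\mu(\Lambda^{1/2})\geq c\Lambda^{1/2}$, which contradicts \eqref{pointwise}. For this $R$, Proposition \ref{mean value} gives $\mu(R)\leq C\fint_{B_R}|s_0|$. Hence $|s_0|\geq c\mu(R)\geq c$ on a set $E\subset B_R$ with $|E|\geq c|B_R|$.

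By Proposition \ref{Remez} and \eqref{index}, some point of $E$ has $\log|g|\geq m(R)-C$. Evaluating $gs_0$ at this point and using \eqref{pointwise} proves the claim.

\step{Step 3}{Conclude by convexity.}

Let $x\in B_{R_0}$. The ball $B_{2R_0}(x)$ contains $B_{3A}$, and $B_{R/2}(x)\subset B_R$ for large $\Lambda$. Therefore
\[
\|\ell\|_{x,2R_0}\geq\tfrac12,\qquad\|\ell\|_{x,R/2}\leq CR^{3/2-\delta}.
\]
By Lemma \ref{three circle}, for $s\leq R_0$ the slope of $\log\|\ell\|_{x,s}$ with respect to $\log s$ is at most
\[
\frac{C+(\frac32-\delta)\log R}{\log R-\log(4R_0)} .
\]
This is less than $d$ when $\Lambda$ is large.
\end{proof}

\begin{proof}[Proof of Theorems \ref{volume thm} and \ref{dimension thm}]
Let $\sigma(y)$ be the supremum of all $s$ such that $(y,\rho)$ is regular for every $\rho\leq s$. It has a positive lower bound on compact sets. We claim that $\sigma\equiv\infty$.

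Suppose not. Put $R_0=8A^2(1+T)$, take $\Lambda$ from Proposition \ref{improvement}, and take $y$ from Lemma \ref{picking}. With $\rho=\sigma(y)/4$, the pair $(x,\rho)$ is regular for all $x\in B_{\Lambda\rho}(y)$. So there is a map of order $d$ on $(y,R_0\rho)$. By Theorem \ref{Koebe}, $(y,\rho')$ is regular for every $\rho'\leq8\rho=2\sigma(y)$. This contradicts the definition of $\sigma(y)$.

Now fix a chart at $(p_0,1)$ and its map $F$. Proposition \ref{improvement} applies for every $R_0$, so $F$ has order $d$ on $(p_0,\infty)$. Its components lie in $\O_d(M)$ and are linearly independent modulo constants. Since $d<3/2$, Theorem \ref{low degree thm} completes the proof.
\end{proof}

\section{Examples}\label{examples}

K\"ahler quotients of flat space are known to have non-negative holomorphic sectional curvature; see \cite[Section 3]{Zhang26}. Related metrics on negative line bundles appear in \cite{CH23,Wang26}. What we add is the growth computation for one such quotient.

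\begin{proof}[Proof of Proposition \ref{example prop}]
Let $S^1$ act on $\C^3$ with weights $(1,1,-1)$, and put
\[
N=\{\xi\in\C^3:|\xi_1|^2+|\xi_2|^2-|\xi_3|^2=1\},\qquad X=N/S^1 .
\]
The action on $N$ is free, and $X$ is a complete K\"ahler surface. The map $z=(\xi_1\xi_3,\xi_2\xi_3)$ identifies it with the blow-up of $\C^2$ at the origin.

\step{Step 1}{Curvature.}

On horizontal vectors, the second fundamental form of $N$ is, up to sign, the Hermitian form
\[
h(v,v)=|\xi|^{-1}(|v_1|^2+|v_2|^2-|v_3|^2).
\]
Let $v$ be a horizontal unit vector. By the Gauss equation, the plane spanned by $v$ and $Jv$ has curvature $h(v,v)^2$ in $N$. The unit normal of $N$ is $J$ times the unit vertical vector, so O'Neill's formula adds $3h(v,v)^2$. The holomorphic sectional curvature of $X$ is thus $4h(v,v)^2\geq0$.

\step{Step 2}{Growth.}

Write $\xi=(a\cosh t,b\sinh t)$ with $a\in S^3$, $b\in S^1$ and $t\geq0$. The $t$-curves have speed $\sqrt{\cosh2t}=|\xi|$, and $|\xi|$ is $1$-Lipschitz on $X$. So the distance from a base point is $r=|\xi|+O(1)$. The orbits have length $2\pi|\xi|$, and therefore
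\[
\vol\{t\leq t_0\}=2\pi^2\int_0^{t_0}\cosh^3t\,\sinh t\,dt=\frac{\pi^2}{2}(\cosh^4t_0-1).
\]
Since $\cosh^2t=(|\xi|^2+1)/2$, the asymptotic volume ratio of $X$ is $1/4$. Also $|z|^2=(|\xi|^4-1)/4$, so $z_1,z_2\in\O_2(X)$.

The product $X\times\C^{n-2}$ has non-negative holomorphic sectional curvature and the same volume ratio. Let $w$ denote the coordinates of $\C^{n-2}$. The monomials $z^\alpha w^\beta$ with $2|\alpha|+|\beta|\leq d$ lie in $\O_d$, and there are $(\frac14+o(1))d^n/n!$ of them.
\end{proof}

This manifold contains a rational curve, so it is not biholomorphic to $\C^n$. For $n=2$, condition \eqref{N3} already holds at $d=4$, since $\dim\O_4(X)\geq6$.

\section{Further questions}\label{questions}

In each question, $(M,\omega)$ is a complete $n$-dimensional K\"ahler manifold with non-negative holomorphic sectional curvature. The example of Section \ref{examples} would be extremal in the first two.

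\begin{question}
If the asymptotic volume ratio of $M$ is greater than $1/4$, is $M$ biholomorphic to $\C^n$?
\end{question}

\begin{question}
Does Theorem \ref{low degree thm} hold for every $d<2$?
\end{question}

The K\"ahler class of that example is non-zero, which suggests a version without a constant.

\begin{question}
If $\omega$ is exact and $M$ has maximal volume growth, is $M$ biholomorphic to $\C^n$?
\end{question}

\end{document}
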